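\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\umdim}{\overline{\mathrm{mdim}}_M}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Metric Mean Dimension of the Navier--Stokes Equations]{Metric Mean Dimension of the Navier--Stokes Equations on the Whole Space: Landau's Bound and Its Sharpness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we establish Landau's estimate for the number of degrees of freedom per unit volume of a viscous fluid directly in infinite volume.For the damped and driven Navier--Stokes equations on $\R^2$, with no assumption of decay or periodicity, the attractor has upper metric mean dimension at most $\frac14(\varepsilon/\nu^3)^{1/2}$, where $\nu$ is the viscosity and $\varepsilon$ is the mean rate of viscous dissipation (Theorem \ref{landau}).
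This comes from a bound of Kaplan--Yorke type for bounded ancient solutions in every dimension, which also carries Ruelle's bound on the entropy per unit volume over to the whole space (Theorem \ref{general}).
The main tool is the localization of metric mean dimension to stable sets. Applied once at every scale, it makes the volume contraction method available although the usual traces are infinite.
We also embed a cubical shift into the attractor of a Kolmogorov flow. This shows that the planar estimate is optimal up to an absolute constant, even for topological mean dimension (Theorem \ref{sharp}).
\end{abstract}

\maketitle

\section{Introduction}

Mean dimension counts the parameters of an infinite-dimensional system per element of the acting group. It goes back to Gromov \cite{Gro99}, and its metric version to Lindenstrauss and Weiss \cite{LW00}.
When translations act on the attractor of a partial differential equation on $\R^d$, metric mean dimension is the number of degrees of freedom per unit volume. In this form it was introduced independently by Collet and Eckmann \cite{CE99a,CE99b}.
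The classical prediction for such a number is Landau's \cite{LL87}: a fluid with viscosity $\nu$ and mean dissipation rate $\varepsilon$ should have about one degree of freedom in each cube whose side is the Kolmogorov length $(\nu^3/\varepsilon)^{1/4}$.

In a bounded container the prediction is well understood. Ruelle \cite{Rue82} and Lieb \cite{Lie84} obtained bounds proportional to the volume for the characteristic exponents and the entropy. Constantin, Foias, Manley and Temam \cite{CFT85,CFMT85} bounded the dimension of invariant sets by following the contraction of volumes, a method that originates with Douady and Oesterl\'e \cite{DO80}.
For planar flows with linear damping, Ilyin, Miranville and Titi \cite{IMT04} found the sharp order on a torus. Ilyin, Patni and Zelik \cite{IPZ16} treated solutions of finite energy on $\R^2$, where the attractor still has finite dimension.

A fluid that is stirred throughout space has infinite energy, and these results do not apply to it. Nor can one pass to the limit from large tori. Their dimension estimates let the resolution tend to zero before the volume tends to infinity, which is the wrong order, and they see only periodic solutions.
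In infinite volume, finite bounds are known for the Ginzburg--Landau equation, reaction--diffusion systems and related models \cite{CE99a,Zel03,Zel23}. They rest on weighted smoothing estimates, and their constants involve uniform bounds for the solutions in place of a mean dissipation rate.
For the damped Navier--Stokes equations on $\R^2$, Zelik \cite{Zel13} developed the dissipative theory of non-decaying solutions.
This leaves the infinite-volume form of the question of Landau and Ruelle: \emph{is the number of degrees of freedom per unit volume finite, and is it controlled by the Kolmogorov length?} We know of no earlier answer to either part.

\smallskip

In this paper, we answer both parts affirmatively in the plane.

\smallskip

Our starting point is the local nature of metric mean dimension. Using a compactness argument of Bowen \cite{Bow72}, Tsukamoto \cite{Tsu22} showed that it is determined by the entropy of pointwise stable sets. He, Zhang and Zhang \cite{HZZ26} recently extended this to amenable groups, by means of a proposition that turns estimates on stable sets into uniform estimates on finite Bowen balls.
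For a fluid, a stable set consists of velocity fields that are close to a given one on \emph{all} of space, and there the equation can be linearized.
The formulas of \cite{Tsu22,HZZ26} fix the radius of the stable set and let the resolution tend to zero, a regime in which linearization is useless. We therefore keep the two in a fixed ratio, insert a long stretch of the time evolution between them, and use the localization argument once at every scale.
The linear problem that remains can be moved to a large torus, where the Lieb--Thirring inequality applies. Since cubes tile $\R^d$, the covering lemma used in \cite{HZZ26} is not needed.

It is natural to ask next whether the resulting bound has the right size. We show that a linearly unstable periodic flow produces a copy of the shift on $[-1,1]^{\Z^d}$ inside the attractor. The construction follows the unstable manifold method that Collet--Eckmann \cite{CE99a} and Zelik \cite{Zel03} applied to constant equilibria. For Kolmogorov flows it matches the upper bound up to a constant factor.

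\smallskip

In dimension three our result is conditional, as it is in bounded domains. It concerns bounded solutions and involves the moment of order $5/2$ of the velocity gradient. We do not obtain a bound in terms of $\varepsilon$ alone.

\smallskip

The results are stated in Section \ref{state}. Section \ref{preli} collects facts on mild solutions, two classical inequalities and the definition of stable sets. Section \ref{main} proves the upper bounds; its central step is Proposition \ref{key}, which estimates the entropy of a stable set. Section \ref{example} contains the construction behind the lower bound.

\section{Statements of main results}\label{state}

Let $d\ge2$, $\nu>0$ and $\alpha\ge0$. Let $g$ be a divergence-free vector field on $\R^d$ that is bounded together with all its derivatives. We study
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u+\nabla p=\nu\Delta u-\alpha u+g,\qquad \dv u=0 .
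\end{equation}
Solutions are understood in the mild sense, recalled in \S\ref{mild}.
By an \emph{ancient family} we mean a nonempty set $\U$ of solutions on $\R^d\times(-\infty,0]$ that is bounded in the supremum norm and closed under the time shifts $u(x,t)\mapsto u(x,t-s)$, $s\ge0$.
\emph{Throughout, $\U$ is an ancient family and $M$ is a bound for its supremum norm.}

The basic example is the family $\U_M$ of all ancient solutions with $|u|\le M$, when it is nonempty. If $d=2$ and $\alpha>0$, the dissipative estimate of \cite{Zel13} shows that $\U_M$ is independent of $M$ for large $M$, and its values at time $0$ form the global attractor. Our proofs do not use this fact.

Write $Q_L=[-L/2,L/2]^d$. For a set $Z$ of vector fields, let $N(Z,K,\delta)$ be the least number of sets covering $Z$, each of diameter at most $\delta$ in the supremum norm on $K$. Following \cite{CE99a,CE99b}, put
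\[
H(\delta)=\limsup_{n\to\infty}\frac{\log N(\U,Q_n\times\{0\},\delta)}{n^d},\qquad
\umdim(\U)=\limsup_{\delta\to0}\frac{H(\delta)}{\log\frac1\delta},
\]
\[
\htop(\U)=\lim_{\delta\to0}\,\limsup_{\tau\to\infty}\,\limsup_{n\to\infty}\frac{\log N(\U,Q_n\times[-\tau,0],\delta)}{\tau n^d}.
\]
These give the \emph{upper metric mean dimension} and the \emph{topological entropy} per unit volume. If $F$ is a continuous function of $\nabla u(x,t)$ or of $\nabla g(x)$, its \emph{mean} is
\begin{equation}\label{mean}
\langle F\rangle=\limsup_{T\to\infty}\,\limsup_{L\to\infty}\ \sup_{u\in\U,\ y\in\R^d}\ \frac1{TL^d}\int_{-T}^0\int_{y+Q_L}F\,dx\,dt .
\end{equation}
The mean dissipation rate is $\varepsilon=\nu\langle|\nabla u|^2\rangle$, where matrices carry the Frobenius norm.

Let $V=V(x,t)$ be the largest eigenvalue of $-\frac12(\nabla u+\nabla u^{\mathsf T})$. This matrix has trace zero, so $V\ge0$. Put $q=1+\frac d2$, let $c_d$ be the Lieb--Thirring constant in \eqref{LT} below, and define
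\[
\Pi(\lambda)=d\,c_d\,\nu^{-d/2}\big\langle (V+\lambda-\alpha)_+^{q}\big\rangle,\qquad\lambda\ge0 .
\]

Our first result holds in every dimension.

\begin{theorem}\label{general}
Every ancient family satisfies
\[
\umdim(\U)\le\inf_{\lambda>0}\frac{\Pi(\lambda)}{\lambda}\qquad\text{and}\qquad\htop(\U)\le\Pi(0).
\]
\end{theorem}

\begin{remark}
For a finite list of Lyapunov exponents $\chi_j$, the Kaplan--Yorke dimension equals $\inf_{\lambda>0}\lambda^{-1}\sum_j(\chi_j+\lambda)_+$. The quantity $\Pi(\lambda)$ plays the role of this sum per unit volume. Note that $M$ does not appear in the bounds.
\end{remark}

The second result is Landau's estimate.

\begin{theorem}\label{landau}
\begin{enumerate}
\item If $d=2$, then
\[
\umdim(\U)\le\frac14\Big(\frac{\varepsilon}{\nu^3}\Big)^{1/2}\qquad\text{and}\qquad\htop(\U)\le\frac{\varepsilon}{32\,\nu^2}.
\]
If moreover $\alpha>0$, then $\varepsilon\le\nu\alpha^{-2}\langle|\curl g|^2\rangle$, and hence
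\[
\umdim(\U)\le\frac{\langle|\curl g|^2\rangle^{1/2}}{4\nu\alpha}.
\]
\item If $d=3$, then $\umdim(\U)\le\frac18\,\nu^{-3/2}\langle|\nabla u|^{5/2}\rangle^{3/5}$.
\end{enumerate}
\end{theorem}

Suppose now that $g$ is periodic under a lattice $G\subset\R^d$. Then $G$ acts by translations on $X=\{u(0):u\in\U_M\}$, which is compact for locally uniform convergence.
Let $\mdim(\U_M)$ be the topological mean dimension of this action divided by the covolume of $G$. It does not change when $G$ is replaced by a sublattice of finite index.

Give $X$ the metric $\sup_xe^{-|x|}|u(x)-u'(x)|$. Closeness in the Bowen metric over a large box implies closeness in the supremum norm on the box, up to a constant factor. The converse holds after enlarging the box by a margin that depends only on the resolution. So the upper metric mean dimension of the action, divided by the covolume, is $\umdim(\U_M)$, and by \cite{LW00},
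\[
\mdim(\U_M)\le\umdim(\U_M).
\]

The last result says that Theorem \ref{landau} (1) gives the correct order of the dimension.

\begin{theorem}\label{sharp}
Let $d=2$. There is an absolute constant $c_*>0$ with the following property. For all $\nu,\alpha>0$ there is a periodic force $g$ with $\curl g\not\equiv0$ such that, for all large $M$,
\[
c_*\frac{\langle|\curl g|^2\rangle^{1/2}}{\nu\alpha}\le\mdim(\U_M)\le\umdim(\U_M)\le\frac14\Big(\frac{\varepsilon}{\nu^3}\Big)^{1/2}\le\frac{\langle|\curl g|^2\rangle^{1/2}}{4\nu\alpha}.
\]
\end{theorem}

\section{Preliminaries}\label{preli}

\subsection{Mild solutions}\label{mild}

Put $\Lambda=\nu\Delta-\alpha$, and let $\mathbb P$ be the Leray projection. For $t>0$ the operator $e^{t\Lambda}\mathbb P\dv$ is convolution with a kernel $K_t$ satisfying
\begin{equation}\label{oseen}
|\nabla^jK_t(x)|\le C_j(\sqrt t+|x|)^{-d-1-j},\qquad j\ge0 .
\end{equation}
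For a bounded tensor field $F$, the field $K_t*F$ is divergence-free. A bounded continuous divergence-free field $u$ is a \emph{mild solution} of \eqref{NS} if, whenever $s<t$,
\[
u(t)=e^{(t-s)\Lambda}u(s)+\int_s^t\Big(e^{(t-\tau)\Lambda}g-K_{t-\tau}*(u\otimes u)(\tau)\Big)d\tau .
\]
By the standard bootstrap based on \eqref{oseen}, the members of an ancient family are smooth, and each derivative is bounded uniformly over the family. For these facts see \cite{GIM99} and \cite[\S\S3--4]{KNSS09}; the smooth force and the damping do not affect the argument.

The following lemma limits the speed at which the pressure spreads a perturbation.

\begin{lemma}\label{weight}
Let $T,A>0$. Let $a$, $F$ and $z_0$ be bounded, with $|a|\le A$. Then
\begin{equation}\label{lin}
z(t)=e^{t\Lambda}z_0-\int_0^tK_{t-s}*(a\otimes z+z\otimes a+F)(s)\,ds
\end{equation}
has a unique bounded solution on $[0,T]$. If $\varphi\equiv1$, or if $\varphi(x)=(1+|x-x_0|)^{-1/2}$ for some $x_0\in\R^d$, then
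\[
\sup_{t\le T}\|\varphi z(t)\|_\infty\le C_{T,A}\Big(\|\varphi z_0\|_\infty+\sup_{t\le T}\|\varphi F(t)\|_\infty\Big),
\]
with a constant independent of $x_0$.
\end{lemma}

\begin{proof}
We have $\varphi(x)\le\varphi(y)(1+|x-y|)^{1/2}$. By \eqref{oseen}, for $t\le T$ the operators $e^{t\Lambda}$ and $K_t*$ therefore have norms at most $C_T$ and $C_Tt^{-1/2}$ with respect to $\|\varphi\,\cdot\,\|_\infty$. The $n$-fold convolution of $t^{-1/2}$ on $(0,\infty)$ is $\pi^{n/2}t^{n/2-1}/\Gamma(n/2)$. Hence the Picard series converges in these norms, which gives existence, uniqueness and the estimate.
\end{proof}

\subsection{Orthonormal systems and Sobolev balls}

The Lieb--Thirring inequality \cite{LT76} states that the negative eigenvalues $E_j$ of $-\nu\Delta-W$ on $L^2(\R^d)$ satisfy
\begin{equation}\label{LT}
\sum_j|E_j|\le c_d\,\nu^{-d/2}\int_{\R^d}W_+^q\,dx .
\end{equation}
By \cite{FHJN21}, $c_d$ is at most $1.456$ times its semiclassical value. In particular,
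\begin{equation}\label{const}
c_2\le\frac{1.456}{8\pi},\qquad c_3\le\frac{1.456}{15\pi^2}.
\end{equation}
We need a version on the torus $\mathbb T_\ell=\R^d/\ell\Z^d$.

\begin{lemma}\label{torus}
Let $0<\theta<1$, and let $W$ be a bounded $\ell$-periodic function. If $e_1,\dots,e_n\in H^1(\mathbb T_\ell;\R^d)$ are orthonormal in $L^2$, then
\[
\sum_{j=1}^n\int_{\mathbb T_\ell}\big(W|e_j|^2-\nu|\nabla e_j|^2\big)\le d\,c_d\,\nu^{-d/2}\int_{Q_{(1+\theta)\ell}}\big(W+C\nu(\theta\ell)^{-2}\big)_+^q ,
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Take a Lipschitz function $\beta$, supported in $Q_{(1+\theta)\ell}$, such that
\[
\sum_{k\in\Z^d}\beta(x+\ell k)^2=1,\qquad b(x):=\sum_{k\in\Z^d}|\nabla\beta(x+\ell k)|^2\le C(\theta\ell)^{-2}.
\]
The fields $f_j=\beta e_j$ are orthonormal in $L^2(\R^d;\R^d)$. Differentiating the first identity shows that the cross terms cancel, so $\int_{\R^d}|\nabla f_j|^2=\int_{\mathbb T_\ell}(|\nabla e_j|^2+b|e_j|^2)$. The left side of the assertion is thus
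\[
\sum_j\int_{\R^d}\big((W+\nu b)\mathbf 1_{Q_{(1+\theta)\ell}}|f_j|^2-\nu|\nabla f_j|^2\big).
\]
Now use the min-max principle and \eqref{LT}. On vector fields every eigenvalue is repeated $d$ times.
\end{proof}

Fix $m=\lfloor d/2\rfloor+1$. By a theorem of Birman and Solomyak \cite{BS67}, for $0<\eta\le1$ the unit ball of $H^m(Q_1;\R^d)$ can be covered by $\exp(C\eta^{-d/m})$ sets of diameter at most $\eta$ in the supremum norm. This has the following consequence on large cubes.

\begin{lemma}\label{sobolev}
Let $L\in\mathbb N$ and $\rho>0$. If $Z$ is a ball of radius $\rho L^{d/2}$ in $H^m(Q_L;\R^d)$, then $\log N(Z,Q_L,\rho)\le CL^d$, where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
We may centre $Z$ at $0$. Divide $Q_L$ into unit cubes $I$, and attach to $f\in Z$ the integers $n_I=\lceil\rho^{-2}\|f\|^2_{H^m(I)}\rceil$. Their sum is at most $2L^d$, so at most $8^{L^d}$ vectors $(n_I)$ occur. Given $n_I$, the restrictions to $I$ are covered by $\exp(Cn_I^{d/2m})\le\exp(Cn_I)$ sets of diameter at most $\rho$. Multiply these numbers over all $I$.
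\end{proof}

\subsection{Stable sets}

For $T>0$, let $\mathcal H_T$ be the closure, under locally uniform convergence on $\R^d\times[0,T+1]$, of the set of fields
\[
(x,t)\mapsto u(x+y,t-T-1),\qquad u\in\U,\ y\in\R^d .
\]
This set is compact. Its members satisfy the same derivative bounds as those of $\U$, and convergence in $\mathcal H_T$ implies locally uniform convergence of all derivatives.

If $u$ and $u+v$ solve \eqref{NS} with the same force, then
\begin{equation}\label{pert}
v(t)=e^{t\Lambda}v(0)-\int_0^tK_{t-s}*(u\otimes v+v\otimes u+v\otimes v)(s)\,ds .
\end{equation}
The force has disappeared, so this equation makes sense for every $u\in\mathcal H_T$. The \emph{$\delta$-stable set} $\Gamma_\delta(u)$ is the set of continuous solutions $v$ of \eqref{pert} on $\R^d\times[0,T+1]$ such that $|v|\le2M$, the field $v(0)$ is $C^1$ and divergence-free, and
\[
|v(x,0)|\le\delta\quad\text{for all }x\in\R^d .
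\]
Stability here refers to the action of spatial translations on the data at time $0$.

\section{Proofs of Theorems \ref{general} and \ref{landau}}\label{main}

The first step estimates the entropy of a stable set after a long time. It is essential that the constant $B$ below does not depend on $T$.

\begin{prop}\label{key}
Let $\lambda,\gamma>0$. There is $B\ge1$ such that, for every sufficiently large $T$, one can find $\delta_0>0$ and $L\in\mathbb N$ with
\[
\log N\big(\Gamma_\delta(u),\,Q_L\times\{T+1\},\,Be^{-\lambda T}\delta\big)\le(\Pi(\lambda)+\gamma)\,TL^d
\]
for all $u\in\mathcal H_T$ and $0<\delta\le\delta_0$.
\end{prop}

\begin{proof}
We shall choose $\theta\in(0,1)$ first, then $T$, and finally $\delta_0$ and $L\ge1/\theta$. Constants $C$ depend only on the equation, on $\U$ and on $\lambda$. Any dependence on $\theta$ or $T$ is shown by a subscript.

\smallskip

\emph{Step 1: reduction to a linear periodic problem.}
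Put $\ell=(1+2\theta)L$. Choose a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $Q_{(1+\theta)L}$ and supported in the interior of $Q_\ell$, with $|\nabla^j\chi|\le C_j(\theta L)^{-j}$. Let $a$ be the $\ell$-periodic extension of $\chi u$. Each of its spatial derivatives is bounded independently of $\theta$, $T$ and $L$.

Let $v\in\Gamma_\delta(u)$. To cut off its initial value without creating divergence, set
\[
A_{ij}(x)=\int_0^1s^{d-2}\big(x_jv_i(sx,0)-x_iv_j(sx,0)\big)\,ds .
\]
The matrix $A$ is antisymmetric and $|A(x)|\le C\delta|x|$. Since $\dv v(0)=0$,
\[
\sum_j\partial_jA_{ij}(x)=\int_0^1\frac{d}{ds}\big(s^{d-1}v_i(sx,0)\big)\,ds=v_i(x,0).
\]
Let $w_0$ be the $\ell$-periodic extension of the field with components $\sum_j\partial_j(\chi A_{ij})$. It is divergence-free, it equals $v(0)$ on $Q_{(1+\theta)L}$, and $\|w_0\|_\infty\le C_\theta\delta$. Let $w$ be the solution of \eqref{lin} with coefficient $a$, initial value $w_0$ and $F=0$. By uniqueness it is periodic.

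Equation \eqref{pert} is \eqref{lin} with coefficient $u+v/2$ and $F=0$. Hence $|v|\le C_T\delta$ by Lemma \ref{weight}. The difference $z=v-w$ solves \eqref{lin} with coefficient $a$ and
\[
F=(u-a)\otimes v+v\otimes(u-a)+v\otimes v .
\]
If $x_0\in Q_L$, both $z(0)$ and $u-a$ vanish within distance $\theta L/2$ of $x_0$. Lemma \ref{weight}, with the weight centred at $x_0$, gives $|z(x_0,T+1)|\le C_{\theta,T}(L^{-1/2}+\delta)\delta$. Thus, once $L$ is large and $\delta_0$ is small in terms of $\theta$ and $T$,
\begin{equation}\label{approx}
|v-w|\le e^{-\lambda T}\delta\qquad\text{on }Q_L\times\{T+1\}.
\end{equation}

\smallskip

\emph{Step 2: singular values.}
Let $\mathsf H$ be the space of divergence-free fields in $L^2(\mathbb T_\ell;\R^d)$. On periodic fields $K_t*$ acts as $e^{t\Lambda}\mathbb P\dv$, where $\mathbb P$ is now the orthogonal projection onto $\mathsf H$. So $w(t)=\Phi_tw_0$, where $\Phi_t$ is the solution operator on $\mathsf H$ of the parabolic equation
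\[
\partial_tw=\mathcal L(t)w:=\Lambda w-\mathbb P\dv(a\otimes w+w\otimes a).
\]
The operator $\Phi_T$ is compact and does not depend on $v$. Denote its singular values by $s_1\ge s_2\ge\cdots$.

For smooth $e\in\mathsf H$, integration by parts gives
\[
(\mathcal Le,e)=-\int_{\mathbb T_\ell}\Big(\nu|\nabla e|^2+\alpha|e|^2+\big((e\cdot\nabla)a\big)\cdot e+\tfrac12(\dv a)|e|^2\Big).
\]
On $Q_\ell$ we have $|\nabla a-\chi\nabla u|+|\dv a|\le C/(\theta L)$ and $\chi V\le V$. Therefore
\begin{equation}\label{form}
((\mathcal L+\lambda)e,e)\le\int_{\mathbb T_\ell}\big(W|e|^2-\nu|\nabla e|^2\big),
\end{equation}
where $W$ is the periodic function equal to $V+\lambda-\alpha+C/(\theta L)$ on $Q_\ell$.

Let $n$ be the number of singular values greater than $e^{-\lambda T}$. Take corresponding orthonormal right singular vectors and evolve them by $\Phi_t$. They are linearly independent at time $T$, hence at all earlier times. Their Gram determinant $J(t)$ satisfies $J(0)=1$, $J(T)=(s_1\cdots s_n)^2$ and
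\[
\tfrac12(\log J)'(t)=\sum_{j=1}^n(\mathcal L(t)e_j,e_j),\qquad 0<t\le T,
\]
where $e_1,\dots,e_n$ is an orthonormal basis of their span at time $t$. By \eqref{form} and Lemma \ref{torus},
\begin{align*}
\sum_j\log^+(e^{\lambda T}s_j)&=\int_0^T\sum_{j=1}^n((\mathcal L+\lambda)e_j,e_j)\,dt\\
&\le d\,c_d\,\nu^{-d/2}\int_0^T\int_{Q_L}(V+\lambda-\alpha)_+^q\,dx\,dt+C\Big(\theta+\frac1{\theta L}\Big)TL^d .
\end{align*}
Here we used that $W$ is bounded by a constant $C$, and that $Q_{(1+\theta)\ell}\setminus Q_L$ has volume at most $C\theta L^d$.

Fix $\theta$ so that $C\theta\le\gamma/8$ in the last display. Since $\U$ is closed under time shifts, the supremum in \eqref{mean} also bounds the corresponding average over $Q_L\times[0,T]$ for every $u\in\mathcal H_T$. Consequently, for $T$ large and then $L$ large,
\begin{equation}\label{sv}
\sum_j\log^+(e^{\lambda T}s_j)\le\Big(\Pi(\lambda)+\frac\gamma2\Big)TL^d\qquad\text{for all }u\in\mathcal H_T .
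\end{equation}

\smallskip

\emph{Step 3: covering.}
All the fields $w_0$ lie in the ball of $\mathsf H$ with centre $0$ and radius $r=C_\theta\delta\ell^{d/2}$. Put $\sigma=3e^{-\lambda T}$. The image of this ball under $\Phi_T$ lies within distance $\sigma r$ of the finite-dimensional ellipsoid $E$ whose semiaxes are the numbers $s_jr$ with $s_j>\sigma$.

Take a maximal $\sigma r$-separated subset of $E$. Inside the span of $E$, the open balls of radius $\sigma r/2$ around its points are disjoint and lie in $\frac32E$. Comparing volumes, it has at most $\prod_{s_j>\sigma}(3s_j/\sigma)$ elements. By \eqref{sv}, the fields $w(T)$ are therefore covered by at most $\exp((\Pi(\lambda)+\gamma/2)TL^d)$ balls of radius $2\sigma r$ in $\mathsf H$.

One more unit of time converts this into a cover in the supremum norm. Every solution $f$ of $\partial_tf=\mathcal Lf$ in $\mathsf H$ satisfies, after its initial time,
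\[
\frac d{dt}\|\nabla^jf\|_2^2+\nu\|\nabla^{j+1}f\|_2^2\le C\|f\|^2_{H^j},\qquad0\le j\le m .
\]
Apply Gronwall's inequality on $[T,T+1]$ to $\sum_{j\le m}(c(t-T))^j\|\nabla^jf\|_2^2$, where $c=\min(1,\nu/m)$. We get $\|f(T+1)\|_{H^m}\le C\|f(T)\|_2$, with $C$ independent of $T$ and $\ell$.

Hence each of our balls is carried, at time $T+1$, into a ball of radius $C_\theta e^{-\lambda T}\delta L^{d/2}$ in $H^m(Q_L)$. By Lemma \ref{sobolev}, such a ball splits into $e^{CL^d}$ sets of diameter at most $C_\theta e^{-\lambda T}\delta$ on $Q_L$. In view of \eqref{approx}, the proposition holds with $B=C_\theta+2$, provided $T$ is also so large that $C\le\gamma T/2$.
\end{proof}

Next we pass from stable sets to solutions that are close only on a finite cube. This is Bowen's argument \cite[Proposition 2.2]{Bow72}, as used for metric mean dimension in \cite{Tsu22} and \cite[Proposition 4.1]{HZZ26}. We give the form we need, which involves two different times and no invariance of the force.

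\begin{prop}\label{local}
Suppose that $N(\Gamma_\delta(u),Q_L\times\{T+1\},\rho)\le N_0$ for all $u\in\mathcal H_T$, where $N_0\in\mathbb N$ and $\rho>0$. Then there is $R\in\mathbb N$ with the following property. For all $n\in\mathbb N$ and $t\le-T-1$, every set $Z\subset\U$ of diameter at most $\delta$ on $Q_{n+R}\times\{t\}$ satisfies
\[
N\big(Z,Q_n\times\{t+T+1\},4\rho\big)\le N_0^{(n/L+1)^d}.
\]
\end{prop}

\begin{proof}
We claim that for some $R_0\in\mathbb N$ the following never happens, whatever $y\in\R^d$ and $t\le-T-1$ are: $N_0+1$ members of $\U$ are pairwise within $\delta$ on $(y+Q_{R_0})\times\{t\}$, and pairwise at least $2\rho$ apart on $(y+Q_L)\times\{t+T+1\}$.

Otherwise take such solutions $u^0_k,\dots,u^{N_0}_k$ for $R_0=k$, and translate them so that $y=0$ and $t=0$. Along a subsequence they converge in $\mathcal H_T$ to $u^0,\dots,u^{N_0}$. The differences $u_k^i-u_k^0$ solve \eqref{pert} with $u=u_k^0$. By \eqref{oseen} and dominated convergence, $v^i=u^i-u^0$ solves \eqref{pert} with $u=u^0$. Also $|v^i(x,0)|\le\delta$ for every $x\in\R^d$. So $v^0,\dots,v^{N_0}$ belong to $\Gamma_\delta(u^0)$ and are pairwise at least $2\rho$ apart on $Q_L\times\{T+1\}$. This contradicts the hypothesis.

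Put $R=R_0+L$, and cover $Q_n$ by $\lceil n/L\rceil^d$ cubes $y+Q_L$ with $y\in Q_{n+L}$. By the claim, on each of them a maximal $2\rho$-separated subset of $Z$ at time $t+T+1$ has at most $N_0$ elements. It gives a cover of $Z$ by $N_0$ sets of diameter at most $4\rho$ on that cube. Take the common refinement of these covers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Fix $\lambda,\gamma>0$ and take $B$ from Proposition \ref{key}. Let $T$ be large, so that in particular $\kappa:=4Be^{-\lambda T}<1$. Let $\delta_0$ and $L$ be given by that proposition. For $\delta\le\delta_0$ we apply Proposition \ref{local} with $\rho=Be^{-\lambda T}\delta$ and $N_0=\lfloor\exp((\Pi(\lambda)+\gamma)TL^d)\rfloor$.

Every value of a member of $\U$ at time $-T-1$ is also the value of a member at time $0$. Hence
\[
N(\U,Q_n\times\{0\},\kappa\delta)\le N(\U,Q_{n+R}\times\{0\},\delta)\,N_0^{(n/L+1)^d}.
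\]
Letting $n\to\infty$, we obtain
\[
H(\kappa\delta)\le H(\delta)+(\Pi(\lambda)+\gamma)T\qquad\text{for all }\delta\le\delta_0 .
\]
The function $H$ is nonincreasing. It is finite because the members of $\U$ are uniformly bounded and uniformly Lipschitz. Iterating the last inequality gives
\[
\umdim(\U)\le\frac{(\Pi(\lambda)+\gamma)T}{\lambda T-\log(4B)}.
\]
Let $T\to\infty$ and then $\gamma\to0$. This proves the first assertion.

For the second, fix $\delta\le\delta_0$ and $k\in\mathbb N$. Start from an optimal cover of $\U$ at resolution $\delta$ on $Q_{n+kR}\times\{-k(T+1)\}$, and apply Proposition \ref{local} $k$ times. As $n\to\infty$, this covers $\U$ by at most
\[
\exp\Big(\big(H(\delta)+k(\Pi(\lambda)+\gamma)T+o(1)\big)n^d\Big)
\]
sets, each of diameter at most $\delta$ on $Q_n$ at all the times $-j(T+1)$, $0\le j\le k$.

The difference of two solutions satisfies \eqref{lin} with their average as coefficient and $F=0$. By Lemma \ref{weight}, our sets therefore have diameter at most $C_T\delta$ on $Q_{n-2\delta^{-2}}\times[-k(T+1),0]$. Letting $n\to\infty$, $k\to\infty$ and $\delta\to0$ in turn yields $\htop(\U)\le\Pi(\lambda)+\gamma$. Since $V$ is bounded, $\Pi$ is continuous, and we may let $\lambda,\gamma\to0$.
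\end{proof}

\begin{proof}[Proof of Theorem \ref{landau}]
Put $V_q=\langle V^q\rangle^{1/q}$. Minkowski's inequality and $\alpha\ge0$ give $\Pi(\lambda)\le d\,c_d\,\nu^{-d/2}(V_q+\lambda)^q$. Take $\lambda=2V_q/d$ in Theorem \ref{general}, or let $\lambda\to0$ if $V_q=0$. Then
\begin{equation}\label{opt}
\umdim(\U)\le d\,c_d\,\frac{q^q}{(d/2)^{d/2}}\Big(\frac{V_q}{\nu}\Big)^{d/2}.
\end{equation}

(1) Let $d=2$ and $\omega=\curl u$. Because $\dv u=0$,
\[
4V^2=|\nabla u|^2+\dv\big((u\cdot\nabla)u\big),\qquad\omega^2=|\nabla u|^2-\dv\big((u\cdot\nabla)u\big).
\]
The average of the divergence of a bounded field over a cube of side $L$ is $O(1/L)$. Hence $4\langle V^2\rangle=\langle\omega^2\rangle=\varepsilon/\nu$. Now \eqref{opt} and Theorem \ref{general} give
\[
\umdim(\U)\le4c_2(\varepsilon/\nu^3)^{1/2},\qquad\htop(\U)\le\tfrac12c_2\,\varepsilon/\nu^2,
\]
and $c_2<1/16$ by \eqref{const}.

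If $\alpha>0$, the vorticity equation implies
\[
\tfrac12\partial_t\omega^2+\dv\big(\tfrac12\omega^2u-\nu\omega\nabla\omega\big)+\alpha\omega^2\le\omega\curl g\le\frac\alpha2\omega^2+\frac{|\curl g|^2}{2\alpha}.
\]
In the averages \eqref{mean} the first two terms contribute $O(1/T)+O(1/L)$. Therefore $\alpha^2\langle\omega^2\rangle\le\langle|\curl g|^2\rangle$, which is the stated bound for $\varepsilon$.

(2) Let $d=3$. The largest eigenvalue of a symmetric $3\times3$ matrix of trace zero is at most $\sqrt{2/3}$ times its norm, so $V\le\sqrt{2/3}\,|\nabla u|$. The claim follows from \eqref{opt} and \eqref{const}, since
\[
3c_3\,(5/2)^{5/2}(3/2)^{-3/2}(2/3)^{3/4}<0.118<\tfrac18 .\qedhere
\]
\end{proof}

\section{The construction of Theorem \ref{sharp}}\label{example}

\emph{In this section $g$ is $\ell_0$-periodic and $u_*$ is a smooth $\ell_0$-periodic stationary mild solution of \eqref{NS}. We assume that the linearization at $u_*$ on $\mathbb T_{\ell_0}$ has an eigenvalue with positive real part.}
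We first find a spatially localized solution of the linearized equation that decays in the past at almost the maximal rate. Superposing its translates and correcting for the nonlinearity then gives a cubical shift. Finally we apply this to a Kolmogorov flow.

\subsection{A localized ancient solution of the linearized equation}

Let $\Phi$ be the time-one solution operator of \eqref{lin} with $a=u_*$ and $F=0$. It acts on all of $L^\infty(\R^d;\mathbb C^d)$, with no divergence condition. Write $I=[0,\ell_0)^d$ and $\|\psi\|_{(1)}=\sum_{k\in\Z^d}\|\psi\|_{L^\infty(I+\ell_0k)}$.

We use the theorem of Bochner and Phillips \cite{BP42}: if $\mathcal A$ is a unital Banach algebra, an element of the convolution algebra $\ell^1(\Z^d;\mathcal A)$ is invertible if and only if its Fourier series is invertible in $\mathcal A$ at every point. (The case of $\Z^d$ follows from that of $\Z$ by induction on $d$.)

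\begin{lemma}\label{packet}
There are numbers $1<r_-<r_+<r_-^2$ and real fields $\psi_n$, $n\le0$, with $\psi_0$ continuous and nonzero, such that for all $j\ge0$ and $n\le0$,
\[
\|\Phi^j\|_{L^\infty\to L^\infty}\le Cr_+^j,\qquad\Phi\psi_{n-1}=\psi_n,\qquad\|\psi_n\|_{(1)}\le Cr_-^n .
\]
\end{lemma}

\begin{proof}
Let $\mathsf B=L^\infty(I;\mathbb C^d)$, so that $L^\infty(\R^d;\mathbb C^d)=\ell^\infty(\Z^d;\mathsf B)$. Let $\mathcal A$ be the algebra of bounded operators on $\mathsf B$. Then $\mathcal W=\ell^1(\Z^d;\mathcal A)$ acts by convolution on $\ell^\infty(\Z^d;\mathsf B)$ and on $\ell^1(\Z^d;\mathsf B)$.

For $0<t\le1$, the operators $e^{t\Lambda}$ and $z\mapsto K_t*(u_*\otimes z+z\otimes u_*)$ belong to $\mathcal W$, with norms at most $C$ and $Ct^{-1/2}$; see \eqref{oseen}. So the Picard series for $\Phi$ converges in $\mathcal W$. Also by \eqref{oseen}, $\|K_t*F\|_{C^{1/2}}\le Ct^{-3/4}\|F\|_\infty$, so $\Phi$ maps $L^\infty$ boundedly into $C^{1/2}$. By the Arzel\`a--Ascoli theorem, the Fourier series $\widehat\Phi(\xi)$, $\xi\in\R^d/2\pi\Z^d$, is a norm-continuous family of compact operators on $\mathsf B$.

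The spectral radius of $\widehat\Phi(\xi)$ is upper semicontinuous in $\xi$, so it attains its maximum $r_*$ at some $\xi_0$. The operator $\widehat\Phi(0)$ is the restriction of $\Phi$ to periodic fields, so $r_*>1$ by our assumption. Choose $1<r_-<r_*<r_+<r_-^2$. By the Bochner--Phillips theorem, $\Phi$ has spectral radius $r_*$ in $\mathcal W$. This gives the bound for $\Phi^j$.

Let $\widehat\Phi(\xi_0)f=\mu f$ with $f\ne0$ and $|\mu|=r_*$. Take a closed disc centred at $\mu$, contained in $\{|z|>r_-\}$, whose boundary $\mathcal C$ misses the spectrum of $\widehat\Phi(\xi_0)$. Take smooth functions $\zeta_0,\zeta_1$ of $\xi$ with values in $[0,1]$, supported near $\xi_0$, such that $\zeta_0(\xi_0)=1$ and $\zeta_1=1$ on the support of $\zeta_0$. Then
\[
\Psi(\xi)=\widehat\Phi(\xi_0)+\zeta_1(\xi)\big(\widehat\Phi(\xi)-\widehat\Phi(\xi_0)\big)
\]
is the Fourier series of an element of $\mathcal W$. If the support of $\zeta_1$ is small enough, $z-\Psi(\xi)$ is invertible for all $\xi$ and all $z\in\mathcal C$. By the Bochner--Phillips theorem again, $(z-\Psi)^{-1}$ lies in $\mathcal W$, and it depends continuously on $z\in\mathcal C$. We may therefore define $\psi_n\in\ell^1(\Z^d;\mathsf B)$ by
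\[
\widehat\psi_n(\xi)=\frac{\zeta_0(\xi)}{2\pi i}\oint_{\mathcal C}z^n(z-\Psi(\xi))^{-1}f\,dz,\qquad n\le0 .
\]
Clearly $\|\psi_n\|_{(1)}\le Cr_-^n$, and $\widehat\psi_0(\xi_0)=f\ne0$. We have $\widehat\Phi=\Psi$ on the support of $\zeta_0$, and $\oint_{\mathcal C}z^{n-1}dz=0$. Hence $\Phi\psi_{n-1}=\psi_n$; in particular $\psi_0$ is continuous. Since $\Phi$ is a real operator, we can finish by taking real parts or imaginary parts.
\end{proof}

\subsection{Embedding a cubical shift}

\begin{prop}\label{embed}
If $M>\|u_*\|_\infty$, then $\mdim(\U_M)>0$.
\end{prop}

\begin{proof}
Normalize the fields in Lemma \ref{packet} so that $|\psi_0(x_0)|=1$ for some $x_0$. Choose $b\in\mathbb N$ with $\sum_{k\ne0}|\psi_0(x_0+b\ell_0k)|\le\frac12$. For $c\in\ell^\infty(\Z^d;\R)$ put
\[
h_n(c)=\sum_{k\in\Z^d}c_k\,\psi_n(\,\cdot-b\ell_0k),\qquad n\le0 .
\]
Then $\Phi h_{n-1}(c)=h_n(c)$ and $\|h_n(c)\|_\infty\le Cr_-^n\|c\|_\infty$. Evaluating at the points $x_0+b\ell_0k$ gives
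\begin{equation}\label{below}
\|h_0(c)\|_\infty\ge\tfrac12\|c\|_\infty .
\end{equation}

By Lemma \ref{weight} and the contraction principle, equation \eqref{pert} with $u=u_*$ can be solved on $[0,1]$ for all initial values $v$ in a small ball of $L^\infty$, and the solution is bounded by $C\|v\|_\infty$. Its time-one map has the form $v\mapsto\Phi v+\mathcal N(v)$, where $\mathcal N(0)=0$ and
\[
\|\mathcal N(v)-\mathcal N(v')\|_\infty\le C(\|v\|_\infty+\|v'\|_\infty)\|v-v'\|_\infty .
\]
For $c\in[-1,1]^{\Z^d}$ and small $\eta>0$, consider the equation
\begin{equation}\label{fixed}
v_n=\eta h_n(c)+\sum_{j<n}\Phi^{n-1-j}\mathcal N(v_j),\qquad n\le0,
\end{equation}
for sequences with norm $\sup_nr_-^{-n}\|v_n\|_\infty$. Since $r_+<r_-^2$, we have $\sum_{j<n}r_+^{n-1-j}r_-^{2j}\le Cr_-^{2n}\le Cr_-^n$. On a ball of radius $O(\eta)$, the sum in \eqref{fixed} is therefore a map with Lipschitz constant $O(\eta)$. So \eqref{fixed} has a unique solution $v(c)$ in this ball, and $c\mapsto v(c)$ has Lipschitz constant $O(\eta)$. Together with \eqref{below}, this gives
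\[
\|v_0(c)-v_0(c')\|_\infty\ge\Big(\frac\eta2-C\eta^2\Big)\|c-c'\|_\infty .
\]
Thus $c\mapsto v_0(c)$ is injective for small $\eta$.

Equation \eqref{fixed} implies $v_n=\Phi v_{n-1}+\mathcal N(v_{n-1})$. Hence the $v_n$ are the values at integer times of an ancient solution $v$ of \eqref{pert}, and $|v|\le C\eta$. The integral in \eqref{pert} is divergence-free, so $\dv v_n=e^{j\Lambda}\dv v_{n-j}$ for all $j\geq 1$. Letting $j\to\infty$ shows that $\dv v=0$. Consequently $u_*+v\in\U_M$ when $\eta$ is small.

By uniqueness, the map $c\mapsto u_*+v_0(c)$ intertwines the shift with the translations by $b\ell_0\Z^d$. It is also continuous from the product topology to locally uniform convergence. Indeed, each $h_n$ is continuous in this sense because $\|\psi_n\|_{(1)}<\infty$. On our small ball, $\Phi$ and $\mathcal N$ preserve locally uniform convergence by the weighted estimate of Lemma \ref{weight}. So the Picard iterates of \eqref{fixed} are continuous in $c$, and they converge uniformly.

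We have thus embedded the shift on $[-1,1]^{\Z^d}$, which has mean dimension $1$ \cite{Gro99,LW00}. It follows that $\mdim(\U_M)\ge(b\ell_0)^{-d}$.
\end{proof}

\subsection{Kolmogorov flows and scaling}

\begin{proof}[Proof of Theorem \ref{sharp}]
In view of Theorem \ref{landau} and the discussion in Section \ref{state}, only the first inequality remains to be proved.

Meshalkin and Sinai \cite{MS61} showed that the Kolmogorov flow is unstable to long waves. We use the following consequence: for viscosity $1$ and no damping, there are $U>0$ and $\ell_0\in2\pi\mathbb N$ such that the linearization at $u_*=(U\sin x_2,0)$ on $\mathbb T_{\ell_0}$ has an eigenvalue with real part $\sigma_0>0$.

Put $\alpha_0=\sigma_0/2$ and $g_0=(1+\alpha_0)u_*$. Then $u_*$ is a stationary solution of \eqref{NS} with data $(1,\alpha_0,g_0)$ in place of $(\nu,\alpha,g)$. Damping shifts the spectrum by $-\alpha_0$, so $u_*$ is still unstable. By Proposition \ref{embed}, the mean dimension for these data is at least some $m_0>0$ for all large $M$. Let $G_0=\langle|\curl g_0|^2\rangle^{1/2}>0$.

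Given $\nu,\alpha>0$, put $\tau=\alpha_0/\alpha$. The rescaling
\[
u(x,t)\longmapsto\sqrt{\nu/\tau}\;u\big(x/\sqrt{\nu\tau},\,t/\tau\big)
\]
carries these solutions to solutions with viscosity $\nu$, damping $\alpha$ and force $g(x)=\nu^{1/2}\tau^{-3/2}g_0(x/\sqrt{\nu\tau})$. It multiplies areas by $\nu\tau$, and $\langle|\curl g|^2\rangle^{1/2}=G_0\tau^{-2}$. Hence, for all large $M$,
\[
\mdim(\U_M)\ge\frac{m_0}{\nu\tau}=\frac{m_0\alpha_0}{G_0}\cdot\frac{\langle|\curl g|^2\rangle^{1/2}}{\nu\alpha}.
\]
The theorem follows with $c_*=m_0\alpha_0/G_0$.
\end{proof}

\end{document}
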